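\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}\def\W{\mathbb W}
\def\EE{\mathscr E}\def\A{\mathscr A}\def\D{\mathscr D}\def\G{\mathscr G}\def\I{\mathcal I}
\def\d{{\rm d}}\def\e{{\rm e}}\def\vv{\varepsilon}\def\lip{{\rm lip}\,}
\def\<{\langle}\def\>{\rangle}
\allowdisplaybreaks

\title{\bf Exact Wasserstein Asymptotics for Empirical Measures of Diffusion Processes on Sub-Riemannian Manifolds and Singular Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(M,\rho,\mu)$ be a compact doubling space with a Poincar\'e inequality which, together with its heat kernel, blows up at almost every point $z$ to a Carnot group $G_z$ of homogeneous dimension $Q$. Let $\theta$ be the $Q$-dimensional density of $\mu$, and let $\mu_t$ be the empirical measure of the diffusion process on $M$. For $Q\ge5$ and every $p\in[1,\infty)$ we prove, under an integrability condition on the volumes of balls, that
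$$t^{\frac p{Q-2}}\W_p(\mu_t,\mu)^p\to\int_M c_p(G_z)\,\theta(z)^{-\frac p{Q-2}}\mu(\d z)\quad\text{in }L^1,$$
where $c_p(G)$ is the least cost of a stationary transport from Brownian interlacements on $G$ to the Haar measure. On equiregular or real-analytic sub-Riemannian manifolds the condition is necessary and sufficient for a finite limit. On Alexandrov and non-collapsed RCD spaces it always holds. For Ahlfors regular spaces with $Q=4$ we compute the limit of $\frac t{\log t}\E[\W_2(\mu_t,\mu)^2]$; on a contact three-manifold it is one eighth of the Popp volume. We also show that the spectral limit formula of Wang and Zhu requires only a spectral gap. Finally, we find the exact asymptotics of the random matching problem on the same spaces for $Q\ge3$.
\end{abstract}

\section{Introduction and Main results}

Let $X_t$ be a reversible diffusion process with generator $L$ and invariant probability measure $\mu$, and let
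$$\mu_t:=\frac1t\int_0^t\delta_{X_s}\d s,\quad t>0.$$
Wang and Zhu \cite{WZ} asked how the Wasserstein distance between $\mu_t$ and $\mu$ reflects the geometry of the state space. On a compact $d$-dimensional Riemannian manifold with empty or convex boundary, they proved that $t\E[\W_2(\mu_t,\mu)^2]\to2\sum_i\lambda_i^{-2}$, where $\lambda_i$ are the non-zero eigenvalues of $-L$. The sum is finite only for $d\le3$. For $d\ge5$ they found the order $t^{-2/(d-2)}$. Trevisan, Wang and Zhu \cite{TWZ} then computed the exact constant on closed four-manifolds, where a logarithm appears. On flat tori of dimension $d\ge5$, Mariani and Trevisan \cite{MT} bounded the upper limit of the rescaled $p$-cost, for a range of $p$, by a constant attached to Brownian interlacements. Wang, Wu and Zhu \cite{WWZ} obtained sharp orders, and the limit in dimension less than four, for a class of diffusions on length spaces.

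In this paper we find the exact asymptotics for hypoelliptic diffusions and for diffusions on singular spaces. The usual tools for exact constants are subadditivity over Euclidean cubes \cite{BB,GT,MT} and pointwise gradient estimates for the heat semigroup \cite{AST,WZ,TWZ}. Neither is available in this generality. We show that the answer is determined by the spectrum below dimension four, and by the tangent cones from dimension four on.

Let $(M,\rho)$ be a compact geodesic space of diameter $D>0$, and let $\mu$ be a probability measure with full support. Write $V(x,r):=\mu(B(x,r))$, and let $f_S$ be the $\mu$-average of $f$ over a set $S$. For finite measures of equal mass and $p\in[1,\infty)$, let
$$\W_p(\nu_0,\nu_1)^p:=\inf_\pi\int\rho(x,y)^p\pi(\d x,\d y),$$
where $\pi$ runs over the couplings of $\nu_0$ and $\nu_1$. The slope of $f$ is $\lip f(y):=\limsup_{x\to y}|f(x)-f(y)|/\rho(x,y)$. The Cheeger energy $\EE(f)=\mu(|\nabla f|^2)$ is the $L^2(\mu)$-relaxation of the functional $\mu((\lip f)^2)$ on Lipschitz functions, see \cite{AGS}. \emph{We always assume that $\EE$ is a quadratic form.} It is then a regular strongly local Dirichlet form. Let $L$, $P_t$ and $X_t$ be its generator, semigroup and diffusion process. We write $\E^x$ and $\E^\mu$ for the expectations when the process starts at $x$ and from $\mu$.

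\begin{enumerate}
\item[{\bf(A1)}] There is $C>0$ such that, for all $x\in M$, $r>0$ and Lipschitz $f$,
$$V(x,2r)\le CV(x,r),\qquad\int_{B(x,r)}|f-f_{B(x,r)}|\,\d\mu\le Cr\int_{B(x,2r)}\lip f\,\d\mu.$$
\end{enumerate}
Under {\bf(A1)} the intrinsic distance of $\EE$ is comparable with $\rho$. By \cite{St}, $P_s$ has a continuous kernel $p_s$ with respect to $\mu$, and
\begin{equation}\label{HK}
\frac{c\,\e^{-C\rho(x,y)^2/s}}{V(y,\sqrt s)}\le p_s(x,y)\le\frac{C\e^{-c\rho(x,y)^2/s}}{V(y,\sqrt s)},\qquad|p_s-1|\le C\e^{-\lambda_1s}\ \text{ for }s\ge D^2.
\end{equation}
Moreover, there is $\alpha>0$ such that for $\rho(x,x')\le\sqrt s$, the difference $|p_s(x,y)-p_s(x',y)|$ is at most $(\rho(x,x')/\sqrt s)^\alpha$ times a Gaussian upper bound of the same form.

A \emph{Carnot group} $G$ is a connected, simply connected Lie group with a stratified Lie algebra $\mathfrak g_1\oplus\cdots\oplus\mathfrak g_k$ and an inner product on $\mathfrak g_1$. Its homogeneous dimension is $Q:=\sum_jj\dim\mathfrak g_j$. Let $o$ be the identity, $\rho$ the left-invariant Carnot--Carath\'eodory distance, $|v|:=\rho(o,v)$ and $B_r:=B(o,r)$. The Haar measure $m$ is bi-invariant, and we normalize it by $m(B_r)=r^Q$. Let $q_s=q_s^G$ be the heat kernel of the sub-Laplacian with respect to $m$. We write $a\cdot v$ for the dilation of $v$ by $a>0$, and $v^H$ for the component of $\log v$ in $\mathfrak g_1$, so that $|v^H|\le|v|$. Multiplication by $(-1)^j$ on $\mathfrak g_j$ defines an automorphism $\iota$, which preserves $\rho$, $m$ and $q_s$.

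\begin{enumerate}
\item[{\bf(A2)}] There is an integer $Q$ such that for $\mu$-a.e.\ $z$ the limit $\theta(z):=\lim_{\vv\to0}\vv^{-Q}V(z,\vv)$ exists in $(0,\infty)$, and there is a Carnot group $G_z$ of homogeneous dimension $Q$ with
$$\Big(M,\frac\rho\vv,\frac\mu{V(z,\vv)},z\Big)\to(G_z,\rho,m,o),\qquad V(z,\vv)\,p_{\vv^2s}\to q_s^{G_z}\qquad(\vv\to0).$$
\end{enumerate}
This is pointed measured Gromov--Hausdorff convergence. Along any sequence $\vv\to0$, the rescaled spaces and $G_z$ embed isometrically in one proper metric space $Z$. In $Z$ the base points converge, the spaces converge locally in the Hausdorff sense, the measures converge vaguely, and the kernels converge along convergent pairs of points for each $s>0$. Compact weighted Riemannian manifolds satisfy {\bf(A1)} and {\bf(A2)}. The examples we have in mind are those of Corollary \ref{C1}.

Let $\nu$ be a random measure on $G$ with $\E\nu=m$ which is \emph{stationary}, i.e.\ invariant in law under left translations. Following Huesmann and Sturm \cite{HS}, we set
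$$c_p(\nu):=\inf_\pi\E\int_{G\times B_1}\rho(x,y)^p\pi(\d x,\d y).$$
The infimum is over \emph{stationary couplings}. These are random measures $\pi$ on $G\times G$, invariant in law under simultaneous left translations, whose first marginal has the law of $\nu$ and whose second marginal is $m$.

For $Q\ge3$ and $0\le f\in C_c(G)$, let $\G f:=\int_0^\infty\!\int q_s(\cdot,y)f(y)m(\d y)\d s$ and $b_j(f):=m\big(f\G(f\cdots\G f)\big)$, with $j$ copies of $f$. The occupation measure $\I_G$ of \emph{Brownian interlacements} is the random measure determined by
\begin{equation}\label{INT}
\E\,\e^{\I_G(f)}=\exp\Big(\sum_{j\ge1}b_j(f)\Big),\qquad\|\G f\|_\infty<1.
\end{equation}
On $\R^d$ it was introduced by Sznitman \cite{Sz}. Its existence on $G_z$ is part of Lemma \ref{Lloc} below. We put
$$c_p(G):=c_p(\I_G),\qquad\theta_*(z):=\inf_{0<r\le D}r^{-Q}V(z,r).$$

\begin{thm}\label{T1}
Assume {\bf(A1)} and {\bf(A2)} with $Q\ge5$, and let $p\in[1,\infty)$.
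\begin{enumerate}
\item[$(1)$] If $\theta_*^{-p/(Q-2)}\in L^1(\mu)$, then the integral
$$\Lambda_p:=\int_Mc_p(G_z)\,\theta(z)^{-\frac p{Q-2}}\mu(\d z)$$
is well defined, $0<\Lambda_p<\infty$, and
$$\lim_{t\to\infty}\sup_{x\in M}\E^x\Big|t^{\frac p{Q-2}}\W_p(\mu_t,\mu)^p-\Lambda_p\Big|=0.$$
\item[$(2)$] If $\theta^{-p/(Q-2)}\notin L^1(\mu)$, then $t^{\frac p{Q-2}}\inf_{x}\E^x[\W_p(\mu_t,\mu)^p]\to\infty$.
\end{enumerate}
\end{thm}

In the critical dimension the quadratic constant is explicit.

\begin{thm}\label{T2}
Assume {\bf(A1)} and {\bf(A2)} with $Q=4$, and $C^{-1}r^4\le V(x,r)\le Cr^4$ for all $x\in M$, $r\le D$. Then, uniformly in $x\in M$,
$$\lim_{t\to\infty}\frac t{\log t}\E^x[\W_2(\mu_t,\mu)^2]=2\kappa,\qquad\kappa:=\int_M\frac{q_1^{G_z}(o,o)}{\theta(z)}\mu(\d z).$$
\end{thm}

The next result uses neither {\bf(A1)} nor {\bf(A2)}. It removes the assumptions on curvature and on the heat kernel from the spectral formulas of \cite{WZ,WWZ} for the stationary process.

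\begin{thm}\label{T3}
Assume that $L$ has a spectral gap. Let $T\in(0,\infty]$ be the trace of $L^{-2}$ on mean-zero functions. Then $t\E^\mu[\W_2(\mu_t,\mu)^2]\to2T$. If $T=\sum_i\lambda_i^{-2}<\infty$, then under $\P^\mu$
$$t\W_2(\mu_t,\mu)^2\to\Xi:=\sum_{i\ge1}2\lambda_i^{-2}\xi_i^2\quad\text{in law},$$
with $\xi_i$ independent standard Gaussian variables. If $T=\infty$, then $t\W_2(\mu_t,\mu)^2\to\infty$ in probability.
\end{thm}

\begin{cor}\label{C1}
\begin{enumerate}
\item[$(1)$] Let $Y_1,\dots,Y_k$ be smooth bracket generating vector fields on a closed connected manifold $M$, with Carnot--Carath\'eodory distance $\rho$. Let $\mu$ have a smooth positive density, so that $L=-\sum_iY_i^*Y_i$. Assume that the structure is equiregular or real-analytic, and let $Q$ be the homogeneous dimension at regular points.

If $Q\ge5$, then $t^{p/(Q-2)}\E^x[\W_p(\mu_t,\mu)^p]$ converges in $(0,\infty]$ for every $p\in[1,\infty)$. The limit is finite if and only if $\theta^{-p/(Q-2)}\in L^1(\mu)$, which always holds in the equiregular case, and it then equals $\Lambda_p$.

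If $M$ is a contact three-manifold, then
$$\frac t{\log t}\E^x[\W_2(\mu_t,\mu)^2]\to\frac{{\rm Popp}(M)}8.$$
\item[$(2)$] Let $M$ be a compact non-collapsed ${\rm RCD}(K,d)$ space, for instance a $d$-dimensional Alexandrov space, and let $\mu=\mathscr H^d/\mathscr H^d(M)$. For $d=4$ the limit in Theorem \ref{T2} is $\mathscr H^4(M)/(8\pi^2)$. For $d\ge5$ the conclusion of Theorem \ref{T1}$(1)$ holds with $\Lambda_p=c_p(\R^d)(\mathscr H^d(M)/v_d)^{p/(d-2)}$, where $v_d$ is the volume of the Euclidean unit ball.
\end{enumerate}
\end{cor}

Thus the logarithm of Ajtai, Koml\'os and Tusn\'ady \cite{AKT} already appears for hypoelliptic diffusions in topological dimension three. We do not determine the asymptotics in case (2) of Theorem \ref{T1}, where the degenerate points dominate. For $Q=4$ we treat only $p=2$ on Ahlfors regular spaces.

It is instructive to compare $\mu_t$ with the empirical measure $\bar\mu_n$ of $n$ independent samples from $\mu$. Let $\mathcal N_G$ be the Poisson process on $G$ with intensity $m$.

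\begin{thm}\label{T4}
Assume {\bf(A1)} and {\bf(A2)} with $Q\ge3$. Let $p\in[1,\infty)$ and $\theta_*^{-p/Q}\in L^1(\mu)$. Then
$$n^{\frac pQ}\W_p(\bar\mu_n,\mu)^p\to\int_Mc_p(\mathcal N_{G_z})\,\theta(z)^{-\frac pQ}\mu(\d z)\quad\text{in }L^1(\P).$$
\end{thm}

So the gain of two dimensions observed in \cite{WZ} persists, provided that dimension means homogeneous dimension. In $\R^d$, subadditivity gives upper and lower bounds for the matching cost with two constants, corresponding to closed and open boundary conditions \cite{BB,GT}. Huesmann and Wachtel \cite{HW} identify the lower constant with the stationary cost. As reported there, the two constants were known to agree for $p=2$. For deterministic quantization in Carnot groups see \cite{DI}.

Our lower bound for $Q\ge5$ adapts the averaging construction of stationary couplings in \cite{HS,HW}. The main step is the upper bound, Proposition \ref{Pgroup}. We multiply a stationary coupling by a Lipschitz cutoff. By Pansu's theorem, the resulting error in the marginals depends, to first order, only on the horizontal flux of the coupling. The automorphism $\iota$ lets us make this flux centered, and then the error averages out. A continuous partition of unity carries the estimate to $M$, so that no tiling or chart is needed.

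Section 2 proves a limit theorem for general random measures. Section 3 deduces Theorems \ref{T1} and \ref{T4} from it. Theorem \ref{T2}, Theorem \ref{T3} and Corollary \ref{C1} are proved in Sections 4, 5 and 6.

\section{Asymptotics for random measures}

In this section we assume {\bf(A1)} and {\bf(A2)} and fix $p\in[1,\infty)$, with conjugate exponent $p'$. Let $\sigma=\sigma_n$ be random probability measures on $M$, and let $\ell=\ell_n\to0$. We often drop the index $n$.

Call a stationary random measure $\nu$ on $G$ with $\E\nu=m$ \emph{admissible} if its law is $\iota$-invariant and it is mixing. Mixing means that $(\nu,\gamma\nu)$ converges in law to a pair of independent copies as $|\gamma|\to\infty$. Since the marginal laws are fixed, the covariances of bounded measurable functionals then tend to zero. In particular $\nu$ is ergodic.

\begin{enumerate}
\item[{\bf(B1)}] $\E\sigma\to\mu$ in total variation. Moreover, there are $\beta>1$ and a Borel function $\omega:M\to(0,\infty]$ in $L^p(\mu)$ such that, for all $k,A\ge1$,
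$$\|\sigma(f)-1\|_{L^k(\P)}\le C(k,A)\big(\ell\omega(x)/r\big)^\beta$$
whenever $\ell\omega(x)\le r\le D$, $\mu(f)=1$ and $0\le f\le A1_{B(x,Ar)}/V(x,r)$.
\item[{\bf(B2)}] For $\mu$-a.e.\ $z$, in the space $Z$ given by {\bf(A2)} for $\vv=\ell_n$, the measures $\sigma/V(z,\ell)$ converge in law, for the vague topology, to an admissible random measure $\nu_z$ on $G_z$.
\end{enumerate}

\begin{thm}\label{TA}
Under {\bf(B1)} and {\bf(B2)}, the function $z\mapsto c_p(\nu_z)$ belongs to $L^1(\mu)$, and
$$Y_n:=\ell^{-p}\W_p(\sigma,\mu)^p\to\int_Mc_p(\nu_z)\mu(\d z)\quad\text{in }L^1(\P).$$
\end{thm}

\subsection{Some lemmas}

The first lemma is a version of the inequalities in \cite{AST,Le}.

\begin{lem}\label{Ldual}
Let $\nu_0,\nu_1,\lambda$ be finite measures on a compact metric space, with $\nu_0$ and $\nu_1$ of equal mass. Let
$$N:=\sup\big\{(\nu_1-\nu_0)(\varphi):\ \varphi\text{ Lipschitz},\ \|\lip\varphi\|_{L^{p'}(\lambda)}\le1\big\}.$$
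If $\nu_0\ge\lambda$, then $\W_p(\nu_0,\nu_1)\le pN$. If also $\nu_1\ge\lambda$, then $\W_p(\nu_0,\nu_1)\le N$.
\end{lem}

\begin{proof}
For $p=1$ this follows from Kantorovich duality. Let $p>1$. For Lipschitz $\varphi$, put $\varphi_\tau:=\inf_x\{\varphi(x)+\rho(x,\cdot)^p/(p\tau^{p-1})\}$. At each point, $\partial_\tau\varphi_\tau\le-(\lip\varphi_\tau)^{p'}/p'$ for a.e.\ $\tau$, see \cite{AGS}. Let $\vartheta:=1-(1-\tau)^p$, $\nu_\tau:=(1-\vartheta)\nu_0+\vartheta\nu_1$ and $a:=\|\lip\varphi_\tau\|_{L^{p'}(\lambda)}$. Then
$$\frac{\d}{\d\tau}\nu_\tau(\varphi_\tau)\le\vartheta'Na-(1-\vartheta)\frac{a^{p'}}{p'}\le\frac{(\vartheta'N)^p}{p(1-\vartheta)^{p-1}}=\frac{(pN)^p}p.$$
Integrate over $[0,1]$ and use $\frac1p\W_p(\nu_0,\nu_1)^p=\sup_\varphi\{\nu_1(\varphi_1)-\nu_0(\varphi)\}$. For the second assertion, take $\vartheta=\tau$ and use $\nu_\tau\ge\lambda$.
\end{proof}

For $r>0$ define
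$$k_{r,z}(x):=\frac{(1-\rho(x,z)/r)^+}{\int(1-\rho(x,z')/r)^+\mu(\d z')},\qquad K_r(x,y):=\int\frac{k_{r,z}(x)k_{r,z}(y)}{\mu(k_{r,z})}\mu(\d z).$$
Then $\int k_{r,z}(x)\mu(\d z)=1$. By doubling, $c\le\mu(k_{r,z})\le C$, and $K_r$ is a symmetric Markov kernel with $K_r(x,\cdot)\le C1_{B(x,2r)}/V(x,r)$. Let $K_r\sigma$ be the probability measure with $\mu$-density $\int K_r(x,\cdot)\sigma(\d x)$. Clearly $\W_p(\sigma,K_r\sigma)\le2r$. The next lemma shows that scales much larger than $\ell$ do not contribute.

\begin{lem}\label{Llarge}
Assume {\bf(B1)}. There is $C>0$ such that, for every $R\ge1$,
$$\limsup_{n\to\infty}\ell^{-p}\E\big[\W_p(K_{R\ell}\sigma,\mu)^p\big]\le\vv_R:=C\int\omega^p\Big(1\wedge\frac\omega R\Big)^{p(\beta-1)}\d\mu.$$
In particular, $\vv_R\to0$ as $R\to\infty$, and $\limsup_n\E Y_n<\infty$.
\end{lem}

\begin{proof}
By \cite{HyK} there are $b\in(0,1)$ and nested Borel partitions $\D_0=\{M\},\D_1,\dots$ such that, with $r_j:=Db^j$, every cube $S\in\D_j$ has diameter at most $Cr_j$ and contains a ball of radius $r_j/C$. By {\bf(A1)} and telescoping, for Lipschitz $\varphi$,
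\begin{equation}\label{MAX}
|\varphi(y)-\varphi_S|\le Cr_j\mathscr M(\lip\varphi)(y),\qquad y\in S\in\D_j,
\end{equation}
where $\mathscr M$ is the Hardy--Littlewood maximal operator.

Let $F$ be the density of $K_{R\ell}\sigma$, and let $J$ be the largest index with $r_J\ge R\ell$. For $j\le J$, call $S\in\D_j$ \emph{good} if $\ell\omega(x)\le r_j$ for some $x\in S$, and \emph{bad} otherwise. Ancestors of good cubes are good, and $M$ is good for large $n$. For a good $S\in\D_j$ put
$$\Delta_S:=\sum_{S'\in\D_{j+1},\,S'\subset S}(F_{S'}-F_S)1_{S'}\ \ (j<J),\qquad\Delta_S:=(F-F_S)1_S\ \ (j=J).$$
Each of the quantities $F_S$, $F_{S'}$, $F(y)$ occurring here equals $\sigma(f)$ for some $f$ allowed in {\bf(B1)}, with $r=r_j$ and with any center $x\in S$. We take $x=y$ if $\ell\omega(y)\le r_j$, and otherwise a point that makes $S$ good. This gives
\begin{equation}\label{DS}
\|\Delta_S(y)\|_{L^p(\P)}\le C\big(1\wedge\ell\omega(y)/r_j\big)^\beta,\qquad y\in S.
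\end{equation}

Let $\tilde F$ equal $F_S$ on each maximal bad cube $S$, and $F$ elsewhere. Such a cube $S\in\D_j$ has a good parent, so $\E F_S\le C$. Also $R\ell\le r_j<\ell\omega$ on $S$. Moving mass inside these cubes, we get
$$\E\big[\W_p(F\mu,\tilde F\mu)^p\big]\le C\ell^p\int_{\{\omega>R\}}\omega^p\d\mu.$$
Next, $\tilde F-1=\sum_{S\text{ good}}\Delta_S$, and each $\Delta_S$ has mean zero. By Lemma \ref{Ldual}, \eqref{MAX} and the boundedness of $\mathscr M$ on $L^{p'}(\mu)$,
$$\W_p(\tilde F\mu,\mu)\le C\Big\|\sum_{j\le J}\sum_{S\in\D_j\text{ good}}r_j|\Delta_S|\Big\|_{L^p(\mu)}.$$
By \eqref{DS} and $\beta>1$, the $L^p(\P)$-norm of this sum at a point $y$ is at most
$$C\sum_{j\le J}r_j\big(1\wedge\ell\omega(y)/r_j\big)^\beta\le C\ell\omega(y)\big(1\wedge\omega(y)/R\big)^{\beta-1}.$$
Fubini's theorem and the triangle inequality complete the proof.
\end{proof}

\subsection{Upper bound estimate}

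On a Carnot group let $\chi_R(x):=(1-|x|/R)^+$ and $\bar\chi_R:=\chi_R/m(\chi_R)$, where $m(\chi_R)=R^Q/(Q+1)$. For $\eta\in(0,1)$ define the local cost
$$\A_{R,\eta}(\nu):=\W_p\big(\bar\chi_R\nu+\eta\bar\chi_{10R}m,\ \nu(\bar\chi_R)\bar\chi_Rm+\eta\bar\chi_{10R}m\big)^p.$$

\begin{prp}\label{Pgroup}
Let $\nu$ be admissible. Then $\E\A_{R,\eta}(\nu)\le C(p,Q,\eta)\,c_p(\nu)$ for all $R$, and
$$\limsup_{R\to\infty}\E\A_{R,\eta}(\nu)\le c_p(\nu).$$
\end{prp}

\begin{proof}
Let $\pi$ be a stationary coupling with first marginal $\nu$ and cost $c<\infty$. It suffices to prove both assertions with $c$ in place of $c_p(\nu)$.

(a) \emph{Centering the flux.} Replace the law of $\pi$ by the average of this law and its image under $\iota$. Then replace $\pi$ by $\E[\pi|\nu]$. We obtain a stationary coupling with the same cost and an $\iota$-invariant law. It is a function of $\nu$, and $\pi(\gamma\nu)=\gamma\pi(\nu)$ a.s.\ for each $\gamma\in G$.

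Write $x=yv$ and disintegrate $\pi$ as $m(\d y)\pi_y(\d v)$. By stationarity and the uniqueness of the Haar measure,
\begin{equation}\label{PALM}
\E\pi=m(\d y)\Lambda(\d v)
\end{equation}
for a probability measure $\Lambda$ with $\int|v|^p\d\Lambda=c$. This measure is $\iota$-invariant, so $\int v^H\d\Lambda=0$. Hence the flux $J(y):=\int v^H\pi_y(\d v)$ satisfies $\E J(y)=0$ and $\E|J(y)|^p\le c$ for a.e.\ $y$. We claim that, for every $b\in L^1(m;\mathfrak g_1)$,
\begin{equation}\label{ERG}
\int\<b(y),J(R\cdot y)\>m(\d y)\to0\quad\text{in }L^p(\P)\text{ as }R\to\infty.
\end{equation}
The $L^p(\P)$-norm of the integral is at most $c^{1/p}\|b\|_1$. So we may assume that $b\in C_c$, and may replace $b$ by its average over balls of radius $1/R$. This amounts to replacing $J(\gamma)$ by $\int_{\gamma B_1}J\d m=\Phi(\gamma^{-1}\nu)$, where $\Phi(\nu)$ is centered and belongs to $L^p(\P)$. Approximating $\Phi$ in $L^p$, we may assume that it is bounded and centered. Then the integral is bounded, and its variance tends to zero by mixing. This proves \eqref{ERG}.

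(b) \emph{Cutting off the coupling.} The measure $\chi_R(x)\pi$ has first marginal $\chi_R\nu$. Move its part with $|v|\le R$ from $x$ to $y$. Spread its part with $|v|>R$ according to $\bar\chi_Rm$, which moves mass by at most $2R\le2|v|$. By \eqref{PALM} and the right invariance of $m$, the expected cost is at most
\begin{equation}\label{COST1}
m(\chi_R)\int|v|^p\big(1_{\{|v|\le R\}}+2^p1_{\{|v|>R\}}\big)\d\Lambda.
\end{equation}
The integral is at most $2^pc$ and tends to $c$.

The measure obtained has the same mass as the target $\nu(\bar\chi_R)\chi_Rm$. Their difference therefore has density $R^{-1}\tilde F_R(R^{-1}\cdot y)$, where $\tilde F_R:=F_R-m(F_R)\bar\chi_1$ and
$$F_R(y):=\int d_R(y,v)\,\pi_{R\cdot y}(\d v),\qquad d_R(y,v):=R\big\{\chi_1\big(y(R^{-1}\cdot v)\big)1_{\{|v|\le R\}}-\chi_1(y)\big\}.$$
We have $|d_R(y,v)|\le|v|$, and $d_R(y,v)=0$ for $y\notin B_2$. So $\E\|F_R\|_p^p\le2^Qc$.

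Now add to both measures the background $\eta\,m(\chi_R)\bar\chi_{10R}m$, which dominates $10^{-Q-1}\eta\,m$ on $B_{9R}$. By Lemma \ref{Ldual} and a dilation, their $\W_p$-distance is then at most $C(p,Q,\eta)R^{Q/p}N_R$, where
$$N_R:=\sup\big\{m(\varphi\tilde F_R):\ \varphi\text{ Lipschitz},\ \|\lip\varphi\|_{L^{p'}(B_9)}\le1\big\}.$$
In view of \eqref{COST1} and the triangle inequality, it remains to prove that $\E N_R^p\le C(p,Q)\,c$ and $\E N_R^p\to0$.

(c) \emph{The error averages out.} Let $\varphi$ be as in the definition of $N_R$. We may assume that it has mean zero on $B_3$. Integrating $\lip\varphi$ along the left translates of a geodesic from $o$ to $v$, we get
$$\|\varphi(\,\cdot\,v)-\varphi\|_{L^{p'}(B_3)}\le|v|,\qquad|v|\le6.$$
Averaging over $v$ gives $\|\varphi\|_{L^{p'}(B_3)}\le C(Q)$. Hence $N_R\le C\|F_R\|_p$, which is the first bound. Mollifying in $v$ and applying the Arzel\`a--Ascoli theorem, we also see that these $\varphi$ form a totally bounded subset of $L^{p'}(B_2)$. So it suffices to show that $m(\psi F_R)\to0$ in $L^p(\P)$ for each fixed bounded function $\psi$.

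By Pansu's theorem \cite{Pa}, $d_R(y,v)\to\<\nabla\chi_1(y),v^H\>$ for a.e.\ $y$ and all $v$, where $\nabla$ is the horizontal gradient. By Jensen's inequality, \eqref{PALM} and dominated convergence,
$$\E\int_{B_2}\big|F_R(y)-\<\nabla\chi_1(y),J(R\cdot y)\>\big|^pm(\d y)\le\int_{B_2}\int\big|d_R(y,v)-\<\nabla\chi_1(y),v^H\>\big|^p\d\Lambda\,\d m\to0.$$
We conclude by \eqref{ERG} with $b=\psi\nabla\chi_1$.
\end{proof}

\begin{lem}\label{Lup}
Assume {\bf(B1)} and {\bf(B2)}. For $R\ge1$ and $\eta\in(0,1)$, the function $z\mapsto\E\A_{R,\eta}(\nu_z)$ is $\mu$-measurable, and
$$(1-\eta^{\frac1p})\limsup_{n\to\infty}(\E Y_n)^{\frac1p}\le\Big(\int\E\A_{R,\eta}(\nu_z)\mu(\d z)\Big)^{\frac1p}+\vv_R^{\frac1p}.$$
\end{lem}

\begin{proof}
Let $r=R\ell$. Adding a common measure to both arguments does not increase $\W_p$. We pass from $(1+\eta)\sigma$ to $(1+\eta)\mu$ through $\sigma+\eta\mu$ and $K_r\sigma+\eta\mu$, and obtain
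\begin{equation}\label{TRI}
\W_p(\sigma,\mu)\le\eta^{\frac1p}\W_p(\sigma,\mu)+\W_p(\sigma+\eta\mu,K_r\sigma+\eta\mu)+\W_p(K_r\sigma,\mu).
\end{equation}
Define
$$a_n(z):=\ell^{-p}\W_p\Big(k_{r,z}\sigma+\eta k_{10r,z}\mu,\ \frac{\sigma(k_{r,z})}{\mu(k_{r,z})}k_{r,z}\mu+\eta k_{10r,z}\mu\Big)^p.$$
Integrated against $\mu(\d z)$, the two arguments give $\sigma+\eta\mu$ and $K_r\sigma+\eta\mu$. By the joint convexity of $\W_p^p$,
$$\W_p(\sigma+\eta\mu,K_r\sigma+\eta\mu)^p\le\ell^p\mu(a_n).$$

Fix $z$ as in {\bf(B2)} with $\omega(z)<\infty$. By {\bf(A2)} and the homogeneity of $G_z$, $V(z,\ell)k_{r,z}\to\bar\chi_R$ along convergent sequences of points, and likewise for $10r$. So $a_n(z)\to\A_{R,\eta}(\nu_z)$ in law. Moreover, $a_n(z)\le(2R)^p\sigma(k_{r,z})$. The latter is bounded in $L^2(\P)$, by doubling and {\bf(B1)} applied to the ball $B(z,\ell(R\vee\omega(z)))$. Hence $\E a_n(z)\to\E\A_{R,\eta}(\nu_z)$, which gives the measurability. Finally,
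$$\E a_n(z)\le CR^p+(2R)^p|\E\sigma-\mu|(k_{r,z}),$$
and the last term tends to zero in $L^1(\mu(\d z))$. So $\E\mu(a_n)\to\int\E\A_{R,\eta}(\nu_z)\mu(\d z)$. The assertion follows from \eqref{TRI} and Lemma \ref{Llarge}.
\end{proof}

\subsection{Lower bound estimate}

\begin{prp}\label{Plow}
Assume {\bf(B2)}. Let $\P_n\le C_0\P$ be probability measures, with expectations $\E_n$. Then there is a measurable function $H$ such that $H(z)\ge c_p(\nu_z)$ for a.e.\ $z$ and
$$\liminf_{n\to\infty}\E_nY_n\ge\mu(H).$$
\end{prp}

\begin{proof}
Let $\pi_n$ be a measurably chosen optimal coupling of $\sigma$ and $\mu$. For $R\in\mathbb N$ put
$$h_R(z):=\liminf_{n\to\infty}\ell^{-p}\E_n\int k_{R\ell,z}(y)\rho(x,y)^p\pi_n(\d x,\d y),\qquad H:=\liminf_{R\to\infty}h_R.$$
Fatou's lemma gives $\mu(H)\le\liminf_n\E_nY_n$. Fix $z$ as in {\bf(B2)} with $H(z)<\infty$. We construct a stationary coupling for $\nu_z$ of cost at most $H(z)$.

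(a) Fix $R$ with $h_R(z)<\infty$. Under $\P_n$ the pairs $(\sigma,\pi_n)/V(z,\ell)$ are tight for the vague topology on $Z$ and $Z\times Z$. Let $(\nu^R,\pi^R)$ be a limit in law along a subsequence realizing $h_R(z)$. These measures live on $G_z$ and $G_z\times G_z$. The law of $\nu^R$ is at most $C_0$ times that of $\nu_z$. By lower semicontinuity, the marginals of $\pi^R$ are dominated by $\nu^R$ and $m$, and
$$\E\int\bar\chi_R(y)\rho(x,y)^p\d\pi^R\le h_R(z).$$
Along the subsequence, the expected rescaled mass that reaches a given compact subset of the open $R$-ball from rescaled distance more than $u$ is $O(u^{-p})$. So no such mass is lost in the limit, and the second marginal of $\pi^R$ equals $m$ on $B_R$.

(b) Let $R':=R-\sqrt R$. Take $\gamma$ with law $\bar\chi_{R'}m$, independent of $(\nu^R,\pi^R)$, and consider $(\gamma^{-1}\nu^R,\gamma^{-1}\pi^R)$. For $a\le\sqrt R$ and $y\in G_z$,
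$$\P(\gamma^{-1}y\in B_a)=\int_{B(y,a)}\bar\chi_{R'}\d m\le a^Q(R/R')^{Q+1}\bar\chi_R(y).$$
Hence the expected cost of $\gamma^{-1}\pi^R$ on $G_z\times B_a$ is at most $a^Q(R/R')^{Q+1}h_R(z)$. Its second marginal equals $m$ on $B_{\sqrt R}$.

Let $(\nu,\pi)$ be a limit in law along a sequence $R\to\infty$ realizing $H(z)$. As in (a), the second marginal of $\pi$ is $m$, the first is dominated by $\nu$, and $\E\int_{G_z\times B_1}\rho^p\d\pi\le H(z)$. For each $g\in G_z$, the laws of $\gamma$ and $\gamma g$ differ by $O(|g|/R)$ in total variation. So $(\nu,\pi)$ is stationary.

The law of $\nu$ is invariant and is dominated by $C_0$ times the ergodic law of $\nu_z$. Hence the two laws coincide. Finally, $\E\pi$ has the form \eqref{PALM}, so the first marginal of $\pi$ has mean $m=\E\nu$. Being dominated by $\nu$, it equals $\nu$. Thus $c_p(\nu_z)\le H(z)$.
\end{proof}

\subsection{Proof of Theorem \ref{TA}}

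Take $H$ from Proposition \ref{Plow} with $\P_n=\P$. It is integrable by Lemma \ref{Llarge}. Let $A_\eta(z):=\limsup_{\mathbb N\ni R\to\infty}\E\A_{R,\eta}(\nu_z)$ and $A:=\sup_{j\ge2}A_{1/j}$. By Proposition \ref{Pgroup},
$$A(z)\le c_p(\nu_z)\le H(z),\qquad\E\A_{R,\eta}(\nu_z)\le C(p,Q,\eta)H(z).$$
In Lemma \ref{Lup} let $R\to\infty$, using the reverse Fatou lemma, and then let $\eta=1/j\to0$. This gives
$$\mu(H)\le\liminf_n\E Y_n\le\limsup_n\E Y_n\le\mu(A).$$
So $A=H$ a.e. Hence $c_p(\nu_z)$ is integrable in $z$, and $\E Y_n\to I:=\int c_p(\nu_z)\mu(\d z)$.

Suppose that $\P(Y_n<I-\vv)\ge\vv$ along a subsequence, for some $\vv>0$. Conditioning on these events contradicts Proposition \ref{Plow}. Thus $\E(I-Y_n)^+\to0$, and therefore $\E|Y_n-I|\to0$.\qed

\section{Proofs of Theorems \ref{T1} and \ref{T4}}

\subsection{Some lemmas}

Assume {\bf(A1)}, and put $\bar P_\tau f:=P_\tau f-\mu(f)$. For bounded $f$, the Markov property gives
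$$\E^x\Big[\Big(\int_0^tf(X_s)\d s\Big)^n\Big]=n!\int_{\tau_1+\cdots+\tau_n\le t}P_{\tau_1}\big(fP_{\tau_2}(f\cdots P_{\tau_n}f)\big)(x)\,\d\tau.$$
Write each $P_{\tau_i}$ as $\mu(\cdot)+\bar P_{\tau_i}$, and integrate out the times attached to $\mu(\cdot)$. The moment becomes
\begin{equation}\label{KAC}
n!\sum\int\bar P\big(f\cdots\bar Pf\big)(x)\ \prod_{i=1}^b\mu\big(f\bar P(f\cdots\bar Pf)\big)\ \frac{(t-|\tau|)^b}{b!}1_{\{|\tau|\le t\}}\d\tau.
\end{equation}
The sum is over $b\ge0$, $j_0\ge0$ and $j_1,\dots,j_b\ge1$ with $j_0+\cdots+j_b=n$. The first factor contains $j_0$ copies of $f$, and equals $1$ if $j_0=0$. The $i$-th factor of the product contains $j_i$ copies. Each of the $n-b$ operators $\bar P$ has its own time variable, and $|\tau|$ is the sum of these times. Let
$$Uf(y):=\int_0^\infty\int|p_\tau(y,y')-1|\,|f(y')|\,\mu(\d y')\d\tau.$$

\begin{lem}\label{Lmom}
For bounded $f$ with $\mu(f)=0$, and all $x\in M$, $t>0$, $k\ge1$,
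$$\|\mu_t(f)\|_{L^k(\P^x)}\le C_k\Big(\sqrt{\mu(|f|Uf)/t}+\|Uf\|_\infty/t\Big).$$
\end{lem}

\begin{proof}
Take an even $n\ge k$ in \eqref{KAC}. Terms with $j_i=1$ for some $i\ge1$ vanish. Each remaining term is at most $(t\mu(|f|Uf))^b\|Uf\|_\infty^{n-2b}$ in absolute value.
\end{proof}

\begin{lem}\label{Lloc}
Assume {\bf(A1)} and {\bf(A2)} with $Q\ge3$. Let $t=t_n\to\infty$, $\ell:=t^{-1/(Q-2)}$ and $x_n\to x_\infty$. Then $\sigma:=\mu_t$ under $\P^{x_n}$ satisfies {\bf(B2)}, and
$$c_p(\nu_z)=c_p(G_z)\theta(z)^{-\frac p{Q-2}}.$$
Moreover, $c_p(G_z)\ge c_0$ for a constant $c_0>0$ independent of $z$.
\end{lem}

\begin{proof}
Fix $z\ne x_\infty$ as in {\bf(A2)}, and write $\theta=\theta(z)$. Let $0\le f\in C_c(Z)$, regarded as a function on $M$ for each $n$. Since $t=\ell^{2-Q}$, we have $\ell^{-Q}\mu_t(f)=\ell^{-2}\int_0^tf(X_s)\d s$. Compute its moments by \eqref{KAC}, substituting $\tau=\ell^2s$. Each $\mu$ in the product is then replaced by $\ell^{-Q}\mu$, which tends to $\theta m$. The factor $(t-|\tau|)^b$ is replaced by $(1-\ell^Q|s|)^b$, which tends to $1$.

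The operator $\bar P_{\ell^2s}$ has kernel $\ell^Q(p_{\ell^2s}-1)\to q_s/\theta$ with respect to $\ell^{-Q}\mu$. By \eqref{HK} and $\theta_*(z)>0$,
$$\sup_{y\in M}\int|p_{\ell^2s}(y,\cdot)-1|f\,\d\mu\le C(z,f)(1\wedge s^{-Q/2}),$$
so dominated convergence applies. Terms with $j_0\ge1$ tend to zero by the Gaussian upper bound, because $\rho(x_n,z)/\ell\to\infty$. Hence the $k$-th moment of $\ell^{-Q}\mu_t(f)$ converges to
$$k!\sum_{b\ge1}\frac1{b!}\sum_{j_1+\cdots+j_b=k}\prod_{i=1}^b\theta b_{j_i}(f).$$
The exponential generating function of these limits is $\exp(\theta\sum_j\lambda^jb_j(f))$. It is finite for small $\lambda$, since $b_j(f)\le m(f)\|\G f\|_\infty^{j-1}$. So the moments determine the law, and $\ell^{-Q}\mu_t$ converges in law to a random measure $\I^\theta$ on $G_z$ with log-Laplace functional $\theta\sum_jb_j$.

This functional is invariant under left translations and under $\iota$, and $\E\I^\theta=\theta m$. As the Green kernel tends to zero at infinity, $b_j(f+f'(\gamma\,\cdot))\to b_j(f)+b_j(f')$ when $|\gamma|\to\infty$. This gives mixing. Thus $\nu_z:=\theta^{-1}\I^\theta$ is admissible, and {\bf(B2)} holds.

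Let $a:=\theta^{-1/(Q-2)}$ and $f_a(x):=a^2f(a\cdot x)$. The scaling of the heat kernel gives $b_j(f_a)=\theta b_j(f)$. So $\I_{G_z}$ exists, and $\nu_z$ has the law of $a^Q$ times its image under the dilation by $a$. Dilating the couplings, we get $c_p(\nu_z)=a^pc_p(G_z)$.

Finally, let $\zeta:=\I_{G_z}(\chi_1)-m(\chi_1)$. For any stationary coupling $\pi$,
$$\E|\zeta|\le\E\int\rho(x,y)\{1_{B_1}(x)+1_{B_1}(y)\}\d\pi.$$
By \eqref{PALM} this gives $\E|\zeta|\le2c_p(G_z)^{1/p}$. The Gaussian bounds \eqref{HK} pass to $q_s^{G_z}$ with constants independent of $z$. So \eqref{INT} yields $\E\zeta^2\ge c$ and $\E\zeta^4\le C$. Since $\E|\zeta|\ge(\E\zeta^2)^{3/2}(\E\zeta^4)^{-1/2}$, the last assertion follows.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{T1}]
By compactness it suffices to consider sequences $t_n\to\infty$ and $x_n\to x_\infty$. Assertion (2) follows from Lemma \ref{Lloc} and Proposition \ref{Plow}.

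For (1), we check {\bf(B1)} with $\omega:=\theta_*^{-1/(Q-2)}$ and $\beta:=(Q-2)/2>1$. The total variation of $\E^x\mu_t-\mu$ is at most $U1(x)/t\le C/t$. Let $f,x,r$ be as in {\bf(B1)}. For $\tau\le r^2$ we use the bound on $\|f\|_\infty$, and for $\tau\ge r^2$ we use \eqref{HK}. This gives
$$\|U(f-1)\|_\infty\le C\Big(\frac{r^2}{V(x,r)}+\int_{r^2}^{D^2}\frac{\d\tau}{V(x,\sqrt\tau)}+1\Big)\le\frac{Cr^{2-Q}}{\theta_*(x)}=Ct\Big(\frac{\ell\omega(x)}r\Big)^{Q-2}.$$
As $\mu(|f-1|)\le2$, Lemma \ref{Lmom} yields {\bf(B1)}. Now apply Theorem \ref{TA} and Lemma \ref{Lloc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Take $\sigma=\bar\mu_n$, $\ell=n^{-1/Q}$ and $\omega=\theta_*^{-1/Q}$. For $f$ as in {\bf(B1)} we have $\|f\|_\infty/n\le A(\ell\omega(x)/r)^Q$. So Bernstein's inequality gives {\bf(B1)} with $\beta=Q/2$. By the Poisson limit theorem, {\bf(B2)} holds, with $\theta(z)\nu_z$ a Poisson process of intensity $\theta(z)m$. A dilation gives $c_p(\nu_z)=\theta(z)^{-p/Q}c_p(\mathcal N_{G_z})$, and Theorem \ref{TA} applies.
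\end{proof}

\section{Proof of Theorem \ref{T2}}

All estimates in this section are uniform in the starting point, and we write $\E$ for $\E^x$. Let $\phi_i$, $i\ge1$, be orthonormal eigenfunctions of $-L$ with eigenvalues $\lambda_i>0$. For a signed measure or density $f$ of total mass zero, with coefficients $\hat f_i$, let $\|f\|_{-1}^2:=\sum_i\hat f_i^2/\lambda_i$. Since $\EE(\varphi)\le\mu((\lip\varphi)^2)$, for densities in $L^2(\mu)$ this norm dominates the quantity $N$ of Lemma \ref{Ldual} with $p=2$ and $\lambda=\mu$.

Fix $\vv\in(0,1)$ and put
$$h:=\mu_t-\mu,\qquad\delta:=\sqrt{t^{-1}\log t},\qquad s:=t^{\vv-1}.$$
We write $P_\tau h(y):=h(p_\tau(y,\cdot))$.

\subsection{Upper bound estimate}

\begin{lem}\label{Len}
If $\tau=\tau(t)\to0$, then $\E\|P_\tau h\|_{-1}^2=(2\kappa+o(1))\,t^{-1}\log(1/\tau)$. Moreover, $\E\|P_sh\|_\infty^k\le Ct^{-2}$ for some $k\ge1$.
\end{lem}

\begin{proof}
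Let
$$\Psi(y):=\sum_i\frac{\e^{-2\tau\lambda_i}}{\lambda_i^2}\phi_i(y)^2=\int_0^\infty a\,\{p_{2\tau+a}(y,y)-1\}\d a.$$
By \eqref{HK}, $0\le\Psi\le C\log(1/\tau)$. By {\bf(A2)} and dominated convergence, $a^2\int p_a(y,y)\mu(\d y)\to\kappa$ as $a\to0$. So $\mu(\Psi)\sim\kappa\log(1/\tau)$. As in \cite{WZ}, the Markov property gives
$$\E^x\|P_\tau h\|_{-1}^2=\frac2{t^2}\int_0^t\sum_i\frac{\e^{-2\tau\lambda_i}}{\lambda_i^2}\big(1-\e^{-\lambda_i(t-a)}\big)P_a(\phi_i^2)(x)\,\d a.$$
The integrand lies between $(1-\e^{-\lambda_1(t-a)})P_a\Psi(x)$ and $P_a\Psi(x)$. So the right side equals $2t^{-1}\mu(\Psi)+O(t^{-2}\|\Psi\|_\infty)$, which proves the first assertion.

By \eqref{HK}, the kernel of $U$ is at most $C\rho^{-2}$. Hence $\|U(f-1)\|_\infty\le C\|f\|_\infty^{1/2}$ for every bounded probability density $f$. By Lemma \ref{Lmom},
\begin{equation}\label{M4}
\|\mu_t(f)-1\|_{L^k(\P)}\le C_k\|f\|_\infty^{1/4}t^{-1/2}\qquad\text{if }\|f\|_\infty\le t^2.
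\end{equation}
Since $\|P_sh\|_\infty^k\le Cs^{-2}\mu(|P_{s/2}h|^k)$, we get $\E\|P_sh\|_\infty^k\le C_ks^{-2}t^{-\vv k/2}$. Take $k$ large.
\end{proof}

Let $\mu_{t,\tau}:=(1+P_\tau h)\mu$. We smooth at two scales, as in \cite{AG}. By \eqref{HK}, $\W_2(\mu_t,\mu_{t,1/t})\le Ct^{-1/2}$. On the event $\{\|P_sh\|_\infty\le\vv\}$ we have $\mu_{t,s}\ge(1-\vv)\mu$, so Lemma \ref{Ldual} gives
$$\W_2(\mu_t,\mu)\le Ct^{-\frac12}+(1-\vv)^{-\frac12}\big(2\|P_{1/t}h-P_sh\|_{-1}+\|P_sh\|_{-1}\big).$$
The complement of this event has probability $O(t^{-2})$. Also,
$$\|P_{1/t}h-P_sh\|_{-1}^2\le\|P_{1/t}h\|_{-1}^2-\|P_sh\|_{-1}^2.$$
By Lemma \ref{Len}, the right side has mean $(2\kappa\vv+o(1))\delta^2$, while $\E\|P_sh\|_{-1}^2\sim2\kappa(1-\vv)\delta^2$. As $\vv$ is arbitrary,
\begin{equation}\label{UP4}
\limsup_{t\to\infty}\delta^{-2}\E[\W_2(\mu_t,\mu)^2]\le2\kappa.
\end{equation}

\subsection{Lower bound estimate}

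Without a curvature bound, $P_s$ need not be close to a contraction for $\W_2$. Instead we test against a smoothed potential of $h$, and show that it is nearly affine at the scale $\delta$ on which mass moves. Let
$$w:=(-L)^{-1}P_sh,\qquad u:=P_{\delta^2}w,\qquad g(y):=\sup_{r\ge\delta}|\nabla w|_{B(y,r)},$$
$$e(y)^2:=\frac1{2\delta^2}\int(u(x)-u(y))^2p_{\delta^2}(y,x)\mu(\d x).$$
By the spectral theorem and Lemma \ref{Len},
\begin{equation}\label{EN}
\mu(e^2)\le\EE(u)\le h(u)=\|P_{(s+\delta^2)/2}h\|_{-1}^2,\qquad\E h(u)\sim2\kappa(1-\vv)\delta^2.
\end{equation}

By relaxation, the Poincar\'e inequality holds for $w$ with $|\nabla w|$ in place of the slope. Telescoping shows that the average of $|w-w_{B(y,\delta)}|$ over $B(y,r)$ is at most $Crg(y)$ for $r\ge\delta$. We integrate $w-w_{B(y,\delta)}$ against the heat kernel, use its Gaussian and H\"older bounds, and sum over dyadic annuli. This gives
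\begin{equation}\label{U1}
|u-u(y)|_{B(y,r)}\le Crg(y)\ \ (r\ge\delta),\qquad|u(x)-u(y)|\le C\Big(\frac{\rho(x,y)}\delta\Big)^\alpha\delta g(y)\ \ (\rho(x,y)\le\delta).
\end{equation}
The first bound and the volume estimate imply that, for all $x,y$,
\begin{equation}\label{U2}
|u(x)-u(y)|\le C(\rho(x,y)+\delta)(g(x)+g(y)),\qquad g(x)\le C\Big(1+\frac{\rho(x,y)}\delta\Big)^4g(y).
\end{equation}

\begin{lem}\label{Lg}
There is $q>2$ such that $\E[\mu(g^q)+\mu_t(g^q)]\le C\delta^q$ for large $t$.
\end{lem}

\begin{proof}
On a non-compact Dirichlet space with two-sided Gaussian bounds, the Riesz transform is bounded on $L^{q_0}$ for some $q_0>2$, see \cite[Remark 1.8(iv) and Theorem 1.9]{CJKS}. Apply this on $M\times\R$ to $f(x)\psi(a/R)$, where $f$ is a finite combination of the $\phi_i$ and $\psi$ is a Schwartz function. Letting $R\to\infty$ gives $\||\nabla f|\|_{q_0}\le C\|(-L)^{1/2}f\|_{q_0}$. By approximation this also holds for $f=w$.

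Now $(-L)^{1/2}w(y)=\mu_t(f_y)$, where
$$f_y:=\frac1{\Gamma(1/2)}\int_0^\infty\tau^{-\frac12}\{p_{s+\tau}(y,\cdot)-1\}\d\tau,\qquad|f_y|\le C(\rho(y,\cdot)+\sqrt s)^{-3}.$$
Since the kernel of $U$ is at most $C\rho^{-2}$, we have $Uf_y\le C(\rho(y,\cdot)+\sqrt s)^{-1}$. Hence $\mu(|f_y|Uf_y)\le C\log t$ and $\|Uf_y\|_\infty\le C\sqrt t$. By Lemma \ref{Lmom}, $\E|\mu_t(f_y)|^{q_0}\le C\delta^{q_0}$. The maximal inequality gives $\E\mu(g^{q_0})\le C\delta^{q_0}$.

Take $q\in(2,q_0)$. By \eqref{U2},
$$\mu_t(g^q)\le C\int g(y)^q\,\delta^{-4}\mu_t(B(y,\delta))\,\mu(\d y).$$
By \eqref{M4}, all moments of $\delta^{-4}\mu_t(B(y,\delta))$ are bounded. H\"older's inequality finishes the proof.
\end{proof}

\begin{lem}\label{Laff}
For $K\ge1$ let $\Theta(y):=\sup_{\rho(x,y)\le K\delta}\{u(x)-u(y)-e(y)\rho(x,y)\}$. Then $\E\mu(\Theta)=o(\delta^2)$.
\end{lem}

\begin{proof}
By \eqref{U2}, $0\le\Theta\le C_K\delta g$. By Lemma \ref{Lg}, the set $\{g>A\delta\}$ contributes at most $C_K\delta^2/A$. Also $\|Lu\|_\infty\le\|P_sh\|_\infty\to0$ in probability. By dominated convergence, it is therefore enough to prove the following deterministic statement for each $z$ as in {\bf(A2)}:

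\smallskip
\emph{along any sequence of realizations with $\delta\to0$, $g(z)\le A\delta$ and $\|Lu\|_\infty\to0$, we have $\delta^{-2}\Theta(z)\to0$.}
\smallskip

Consider $\delta^{-2}(u-u(z))$ on $(M,\rho/\delta)$. By \eqref{U1} and \eqref{U2}, these functions are locally equicontinuous and have uniform polynomial growth. So every subsequence has a further subsequence converging locally uniformly to a function $\bar u$ on $G_z$, with
$$\bar u(o)=0,\qquad\int_{B_r}|\bar u|\,\d m\le CAr^5\quad(r\ge1).$$
Since $\|P_{\delta^2\tau}u-u\|_\infty\le\delta^2\tau\|Lu\|_\infty$, {\bf(A2)} and \eqref{HK} give $\bar u=\int q_\tau(\cdot,y)\bar u(y)m(\d y)$ for all $\tau>0$.

Let $E_i$ be an orthonormal basis of $\mathfrak g_1$, viewed as left-invariant vector fields. The Gaussian bounds for derivatives of $q_\tau$, see \cite{VSC}, show that $E_iE_j\bar u(x)=O(\tau^{-1}\tau^{1/2})$ as $\tau\to\infty$. So each $E_j\bar u$ is constant, and $\bar u(x)=\<\xi,x^H\>$ for some $\xi\in\mathfrak g_1$. Under $q_1(o,\cdot)m$, the vector $x^H$ is Gaussian with covariance twice the identity. Hence
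$$\delta^{-2}e(z)^2\to\frac12\int\<\xi,x^H\>^2q_1(o,x)m(\d x)=|\xi|^2.$$
Therefore $\limsup\delta^{-2}\Theta(z)\le\sup_{|x|\le K}\{\<\xi,x^H\>-|\xi||x|\}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\pi(\d x,\d y)$ be an optimal coupling of $\mu_t$ and $\mu$. Split the integral $h(u)=\int(u(x)-u(y))\d\pi$ at $\rho=K\delta$. By \eqref{EN} and \eqref{U2},
$$h(u)\le\sqrt{h(u)}\,\W_2(\mu_t,\mu)+\mu(\Theta)+C\int_{\{\rho>K\delta\}}\rho(x,y)(g(x)+g(y))\d\pi.$$
By \eqref{UP4}, $\E\pi(\rho>K\delta)\le CK^{-2}$. So H\"older's inequality and Lemma \ref{Lg} bound the mean of the last term by $C\delta^2K^{2/q-1}$. With Lemma \ref{Laff} we obtain
$$\E h(u)\le\big(\E h(u)\cdot\E[\W_2(\mu_t,\mu)^2]\big)^{\frac12}+o(\delta^2)+C\delta^2K^{\frac2q-1}.$$
Let $t\to\infty$, using \eqref{EN}, then $K\to\infty$, and finally $\vv\to0$. This gives $\liminf_{t\to\infty}\delta^{-2}\E[\W_2(\mu_t,\mu)^2]\ge2\kappa$. Together with \eqref{UP4}, it proves the theorem.
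\end{proof}

\section{Proof of Theorem \ref{T3}}

We work under $\P^\mu$ and put $Z_t:=\sqrt t(\mu_t-\mu)$. By \cite{KV}, the finite-dimensional distributions of $(Z_t(f))_{f\in L^2(\mu)}$ converge to those of a centered Gaussian process $\Gamma$, with $\E\Gamma(f)^2=2\mu(f(-L)^{-1}f)$ for $\mu(f)=0$. By the ergodic theorem, $\W_2(\mu_t,\mu)\to0$ a.s.

(a) \emph{Lower bound.} Let $f$ be Lipschitz with constant $\Lambda$. For $a>0$ put $l_a(y):=\sup_{0<\rho(x,y)<a}|f(x)-f(y)|/\rho(x,y)$. The Cauchy--Schwarz and Markov inequalities for an optimal coupling give
$$(\mu_t-\mu)(f)\le\W_2(\mu_t,\mu)\big\{\mu(l_a^2)+\Lambda^2a^{-2}\W_2(\mu_t,\mu)^2\big\}^{\frac12}.$$
Here $\mu(l_a^2)\to\mu((\lip f)^2)$ as $a\to0$. By the definition of $\EE$, there are Lipschitz functions $f_i$ with $\mu((\lip f_i)^2)\le1$ which are $L^2(\mu)$-dense in $\{\EE\le1\}$. For every $N$ we obtain
$$\sqrt t\,\W_2(\mu_t,\mu)\ge\max_{i\le N}Z_t(f_i)-o(1)\quad\text{in probability}.$$
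So every limit law of $\sqrt t\,\W_2(\mu_t,\mu)$ on $[0,\infty]$ stochastically dominates $\sup_i\Gamma(f_i)$.

On the Hilbert space of mean-zero functions with inner product $\EE$, the covariance operator of $\Gamma$ is $2L^{-2}$. Hence this supremum has the law of $\sqrt\Xi$ if $T<\infty$, and is a.s.\ infinite if $T=\infty$. This settles the case $T=\infty$.

(b) \emph{Upper bound.} Let $T<\infty$. Then the spectrum is discrete, and we use the norm $\|\cdot\|_{-1}$ of Section 4. We have $\E Z_t(\phi_i)^2\le2/\lambda_i$, with equality in the limit. So $\|Z_t\|_{-1}^2\to\Xi$ in law with converging means. In particular, these variables are uniformly integrable as $t\to\infty$.

For each Lipschitz $f$, a.s.\ $Z_t(f)=\sum_iZ_t(\phi_i)\mu(f\phi_i)$. Both sides are continuous under uniform convergence with bounded Lipschitz constants. So the identity holds a.s.\ for all Lipschitz $f$ at once, and we may use $\|\cdot\|_{-1}$ in Lemma \ref{Ldual}. In particular,
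\begin{equation}\label{DOM}
\sqrt t\,\W_2(\mu_t,\mu)\le2\|Z_t\|_{-1}.
\end{equation}

Let $\vv\in(0,1)$. Choose $N$, and bounded mean-zero functions $\psi_i$ close to $\phi_i$ in $L^2(\mu)$, such that $g_t:=\sum_{i\le N}Z_t(\phi_i)\psi_i$ satisfies $\sup_t\E\|Z_t-g_t\|_{-1}^2\le\vv^2$. With probability tending to one, $\|g_t\|_\infty\le\vv\sqrt t$. On this event the measure $(1+g_t/\sqrt t)\mu$ dominates $(1-\vv)\mu$. Comparing it with $\mu_t$ and with $\mu$ by Lemma \ref{Ldual}, we get
$$\sqrt t\,\W_2(\mu_t,\mu)\le\frac{2\|Z_t-g_t\|_{-1}+\|g_t\|_{-1}}{\sqrt{1-\vv}}\le\frac{\|Z_t\|_{-1}+3\|Z_t-g_t\|_{-1}}{\sqrt{1-\vv}}.$$
Letting $\vv\to0$ and using (a), we obtain the convergence in law. By \eqref{DOM} the means converge as well.\qed

\section{Proof of Corollary \ref{C1}}

(1) The Cheeger energy is $\sum_i\mu(|Y_if|^2)$, see \cite[Section 11]{HaK}. Assumption {\bf(A1)} holds by \cite{NSW,Je}. In the real-analytic case the growth vector is maximal outside a proper analytic subset. So in both cases almost every point is regular, with the same $Q$. At a regular point the nilpotent approximation is a Carnot group $G_z$. In privileged coordinates the rescaled distances and measures converge to those of $G_z$ by \cite{Be}, and the heat kernels converge by \cite[Theorem A]{CHT}. This is {\bf(A2)}.

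By \cite{NSW},
$$V(z,r)\asymp\sum_I|\lambda_I(z)|r^{d(I)}\quad\text{uniformly in }z\in M,\ r\le D.$$
Here $I$ runs over finitely many frames of iterated brackets, $\lambda_I$ is the volume of the frame, and $d(I)$ is its total length. Let $z$ be regular. Dividing by $r^Q$ and letting $r\to0$, we see that $\lambda_I(z)=0$ for $d(I)<Q$, and that $\theta(z)\asymp\sum_{d(I)=Q}|\lambda_I(z)|$. Hence $c\,\theta\le\theta_*\le\theta$ a.e., and the two cases of Theorem \ref{T1} are complementary. In the equiregular case the last sum is continuous and positive on $M$, so $\theta$ is bounded below and $V(z,r)\asymp r^Q$.

A contact three-manifold is equiregular with $Q=4$, and $G_z$ is the Heisenberg group. The Popp measure gives volume one to $(E_1,E_2,[E_1,E_2])$ for any orthonormal horizontal frame $E_1,E_2$. With respect to this measure, the heat kernel of $E_1^2+E_2^2$ on the Heisenberg group has the on-diagonal value
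$$\frac1{8\pi^2}\int_\R\frac\lambda{\sinh\lambda}\,\d\lambda=\frac1{16}$$
at time one. So $\kappa={\rm Popp}(M)/16$, and Theorem \ref{T2} applies.

(2) A compact ${\rm RCD}(K,N)$ space with $N<\infty$ satisfies {\bf(A1)}, by the Bishop--Gromov inequality and \cite{Ra}. In the non-collapsed case $V(z,r)\asymp r^d$. At almost every point the tangent cone is $\R^d$ and $\theta=v_d/\mathscr H^d(M)$, see \cite{DG}. The heat kernels converge along blow-ups by \cite{AHT}, so {\bf(A2)} holds. With our normalization of $m$ we have $q_1^{\R^4}(o,o)=v_4/(16\pi^2)$. The assertions follow from Theorems \ref{T1} and \ref{T2}.\qed

\end{document}
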